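\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{nosep,topsep=0.3em,label=(\roman*)}
\setlist[itemize]{nosep,topsep=0.3em}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\WR}{\operatorname{WReach}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Oh}{\mathcal{O}}

\title{An Approximation Scheme for the Asymmetric\\ Traveling Salesman Problem in Planar Graphs}
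\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Asymmetric Traveling Salesman Problem (ATSP) asks for a cheapest closed walk through all vertices of a directed graph. It is APX-hard in general. On planar graphs, the undirected problem has had a PTAS since the 1990s, whereas only constant factors were known for the directed one. The usual tools break down in two places: planar digraphs have no light spanners, and solutions of different parts can be combined only if their flows nearly agree along the common boundary.

We give a deterministic PTAS for ATSP in planar digraphs with arbitrary nonnegative costs. We view tours as integer functions on the faces, which leads to a Baker-type decomposition along directed cycles. A linear program whose constraints are separated by dynamic programming takes the place of the spanner. To round it, we merge a constant number of random local solutions into a single integral one that follows their average, and we show that the connectivity lost in doing so is cheap to restore.
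\end{abstract}

\section{Introduction}

Most basic connectivity problems are APX-hard, and a long line of research asks which of them admit a polynomial-time approximation scheme (PTAS) on planar graphs. The traveling salesman problem was among the first to be studied in this way. For undirected planar graphs, Grigni, Koutsoupias, and Papadimitriou~\cite{GKP95} found a PTAS for unit costs, Arora, Grigni, Karger, Klein, and Woloszyn~\cite{AGKKW98} handled arbitrary costs, and Klein~\cite{Kle08} achieved linear running time. This paper is about the directed problem.

Formally, an instance of the \emph{Asymmetric Traveling Salesman Problem} (ATSP) is a strongly connected digraph $G=(V,E)$ with costs $c\colon E\to\mathbb{Q}_{\ge0}$. The task is to find a cheapest closed walk that visits every vertex. Equivalently, we look for a cheapest \emph{tour}, that is, a nonnegative integral circulation whose support connects $V$. We denote its cost by $\OPT$. In \emph{planar ATSP}, the undirected graph underlying $G$ is planar, as for a road map with one-way streets.

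Oveis Gharan and Saberi~\cite{OS11} gave the first constant-factor approximation for planar ATSP, with ratio $22.5(1+1/|V|)$. Constant factors were later obtained for all digraphs~\cite{STV20,TV22}, and the most recent ratios are below $15$~\cite{Vyg26} and about $12.26$~\cite{HY26}. We are not aware of a better guarantee for weighted planar digraphs, nor of a quasi-polynomial approximation scheme, even for unit costs. An analysis against the Held--Karp relaxation cannot go below $2$, because the gap instances of Charikar, Goemans, and Karloff~\cite{CGK06} are planar (see~\cite{OS11}).

The standard route to a planar PTAS goes back to Baker~\cite{Bak94} and Klein~\cite{Kle08}. One passes to a subgraph of cost $\Oh(\OPT)$, buys a small fraction of it so that the instance falls apart into parts of bounded treewidth, and solves these independently. Global connectivity requirements resist this approach. Neuwohner, Traub, and Zenklusen~\cite{NTZ25} recently extended it to higher connectivity in undirected graphs with bounded cost ratio. Their \emph{safe covers} ensure that every minimal cut is either dealt with by the bought edges or confined to one part. We start from this principle, but directions create two new difficulties.

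First, no way is known to sparsify the instance. In particular, light spanners do not exist.\footnote{Take directed paths $x_1,\dots,x_\ell$ and $y_1,\dots,y_\ell$ of cost $0$, arcs $(x_i,y_i)$ of cost $1$, and arcs $(x_\ell,x_1)$, $(y_\ell,y_1)$, $(y_1,x_1)$ of cost $2$. Then $\OPT\le 7$, but preserving distances within a factor less than $3$ requires all $\ell$ arcs of cost $1$.} Second, the parts are not independent. In an undirected graph, parity defects along a bought cycle are corrected by one more copy of the cycle. In a digraph, the solution of a part may take many units of flow from one place on the cycle and return them at another. Restoring flow conservation then takes many copies, which cancels the gain from buying only a small fraction of the arcs. The goal of this paper is to overcome both difficulties.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, there is a deterministic polynomial-time algorithm that, given a strongly connected planar digraph with arbitrary nonnegative arc costs, computes a tour of cost at most $(1+\varepsilon)\cdot\OPT$.
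\end{theorem}

Planar ATSP contains the planar Hamiltonian cycle problem~\cite{GJT76}, so it has no fully polynomial scheme unless $\mathrm{P}=\mathrm{NP}$. In this sense, Theorem~\ref{thm:main} settles its approximability. The exponent of our running time is triply exponential in $1/\varepsilon$, and we have not tried to optimize it. Our proof uses that all vertices must be visited; it does not cover the variant with a prescribed subset of terminals.

\subsection{Further related results}

In general digraphs, ATSP is NP-hard to approximate within any factor below $75/74$~\cite{KLS15}. The algorithm of~\cite{OS11} follows the thin-tree method of Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi~\cite{AGMOS17} and extends to bounded orientable genus. Erickson and Sidiropoulos~\cite{ES14} improved the dependence on the genus, and Marx, Salmasi, and Sidiropoulos~\cite{MSS16} obtained constant factors for nearly embeddable graphs. For undirected planar graphs, Le~\cite{Le26} recently obtained PTASs for many connectivity problems without using spanners, by embedding the metric into graphs of logarithmic treewidth. That result concerns symmetric distances.

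We use several known ideas. Planar circulations were represented by potentials on faces in~\cite{Has81,KNK93}. That a Held--Karp solution gives the dual graph large girth is central to~\cite{OS11}. Enumerating the cuts that cross a fixed spanning tree few times is familiar from~\cite{Kar00}. Our way of merging solutions is a discrete version of lamination in the calculus of variations (see~\cite{Dac08}), and our truncation of tours imitates the logarithmic cutoff from potential theory. Apart from the ellipsoid method~\cite{GLS88}, we use two results as black boxes: the decomposition of Klein, Plotkin, and Rao~\cite{KPR93} and a bound on weak coloring numbers~\cite{HOQRS17}.

\subsection{Organization of the paper}

Section~\ref{sec:overview} sets up the notation and states the ingredients of the algorithm. Section~\ref{sec:decomposition} constructs our decompositions. Section~\ref{sec:lp} presents the linear program that replaces sparsification. Section~\ref{sec:repair} shows how to restore connectivity. Section~\ref{sec:ptas} combines these results to prove Theorem~\ref{thm:main}.

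\section{Overview of techniques}\label{sec:overview}

Throughout, $\Oh(\cdot)$ hides absolute constants only. We fix a plane embedding of $G$ and assume that $|V|\ge2$ and that there are no loops. We also assume that each vertex is incident to at most three arcs. To achieve this, replace each vertex of larger degree by a directed cycle of cost zero with one vertex per incident arc. Tours translate in both directions at the same cost. We write $n\coloneqq|E|$.

\subsection{Instance decomposition via height functions}

Let $\Phi$ be the set of faces, and let $D=(\Phi,E)$ be the dual digraph, in which each arc goes from the face on its left to the face on its right. The notation $e=(p,q)$ always refers to the ends of $e$ in $D$. Paths and cycles in $D$ are simple. Unless we call them directed, they may use arcs \emph{forward} or \emph{backward}. An arc is \emph{inside} $B\subseteq\Phi$ if both of its ends lie in $B$.

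For $h\colon B\to\mathbb{R}$ and an arc $e=(p,q)$ inside $B$, let $\partial h(e)\coloneqq h(q)-h(p)$. We call $h$ \emph{monotone} if $\partial h\ge0$. An arc with $\partial h(e)=0$ is \emph{flat}, and so is a cycle consisting of such arcs. An arc is flat for a sum of monotone functions if and only if it is flat for every summand.

\begin{definition}[height function]
A \emph{height function} is a monotone function $h\colon\Phi\to\Z$. Its \emph{pieces} are the vertex sets of the connected components of the graph on $\Phi$ formed by the flat arcs. A \emph{tour on $B\subseteq\Phi$} is a monotone function $B\to\Z$ without a flat cycle.
\end{definition}

By planar duality, the circulations of $G$ are the vectors $\partial h$ with $h\colon\Phi\to\mathbb{R}$, integral circulations come from integral $h$, and the minimal cuts of $G$ are the cycles of $D$. Hence the tours of $G$ correspond to the tours on $\Phi$, and we identify the two. We write $c(h)\coloneqq\sum_{e\in E}c(e)\,\partial h(e)$.

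For monotone $h\colon\Phi\to\mathbb{R}$, let $\dist_h$ be the undirected distance in $D$ with lengths $\partial h$. Note that $|h(p)-h(q)|\le\dist_h(p,q)$. A \emph{fractional tour} is a monotone $f\colon\Phi\to\mathbb{R}$ for which every cycle of $D$ has $\partial f$-length at least $2$. These are the solutions of the Held--Karp relaxation. Every tour is a fractional tour, and the constraints can be separated by a minimum cut computation.

We often round a function $f$ to $\lfloor f+\theta\rfloor$ with a uniformly random $\theta\in[0,1)$. This preserves monotonicity, has expectation $f$, and has at most $|\Phi|+1$ outcomes.

The role of the bought edges is played by a height function $\kappa$, that is, by a union of directed cycles of $G$. Every minimal cut contains one of its arcs or lies inside one of its pieces. The next lemma says how many copies of $\kappa$ we need to combine solutions of the pieces.

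\begin{lemma}\label{lem:glue}
Let $\kappa$ be a height function, and let $u\colon\Phi\to\Z$ be monotone on each piece of $\kappa$. Suppose that $|u-v|\le t$ on $\Phi$ for a monotone function $v$ and an integer $t$. Then $h\coloneqq u+(2t+1)\kappa$ is a height function. Inside the pieces of $\kappa$ we have $\partial h=\partial u$, and all other arcs satisfy
\[
1\le\partial h(e)\le\partial v(e)+(4t+1)\,\partial\kappa(e).
\]
\end{lemma}
\begin{proof}
Arcs inside a piece have $\partial\kappa(e)=0$. All other arcs have $\partial\kappa(e)\ge1$ and $|\partial u(e)-\partial v(e)|\le2t$.
\end{proof}

Cheap height functions with small pieces exist for a simple reason: if $k$ is monotone and $|\partial d|\le\partial k$, then $k+d$ and $k-d$ are monotone, too. Thus, after adding $k$, the level sets of a distance function are bounded by directed cycles of $G$.

\begin{theorem}\label{thm:dec}
Given a monotone $k\colon\Phi\to\mathbb{Q}$ and a rational $s>0$, we can compute in polynomial time a height function $\kappa=\Dec(k,s)$ with $c(\kappa)=\Oh(c(k)/s)$ such that $\dist_k(p,q)\le s$ whenever $p$ and $q$ lie in the same piece of $\kappa$.
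\end{theorem}

\begin{corollary}\label{cor:constant}
If $f$ is a fractional tour, then $b\coloneqq\Dec(f,1/2)$ is a tour of cost $\Oh(c(f))$. Every path inside a piece of $b$ has $\partial f$-length at most $1/2$.
\end{corollary}

Applying Corollary~\ref{cor:constant} to a cheapest fractional tour, we obtain a tour $a$ with $c(a)=\Oh(\OPT)$, which we fix from now on.

\subsection{Solving the pieces without a sparsifier}

Let $1/\eta$ and $M$ be positive integers, and let $R\coloneqq2^{16/\eta}$. For a face $o$, consider the ball
\[
B_o\coloneqq\{p\in\Phi\colon\dist_a(o,p)\le M\}.
\]
It can have large treewidth, because arcs that $a$ does not use have length zero. Nevertheless, we can optimize over those tours on $B_o$ that have small width together with a spanning tree contained in $a$. We show that every tour is close, on $B_o$, to a convex combination of such tours plus a monotone remainder. Imposing this property on all balls at once gives a linear program and the following result.

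\begin{theorem}\label{thm:lp}
In time $n^{\Oh(RM)}$ times a polynomial in the input size, we can compute a fractional tour $f$ with $c(f)\le\OPT$ and, for each face $o$,
\begin{itemize}
\item a distribution on at most $|\Phi|+1$ tours $g$ on $B_o$ with $|g|\le3RM$, whose mean we denote by $\bar g_o$, and
\item a monotone function $r_o\colon B_o\to\mathbb{Q}$,
\end{itemize}
such that the following holds with $d_o\coloneqq\dist_{f+a}(o,\cdot)$:
\begin{align}
|\bar g_o(p)+r_o(p)-f(p)+f(o)|&\le\eta\,d_o(p)&&\text{for }p\in B_o,\label{eq:height}\\
\partial(\bar g_o+r_o)(e)&\le(1+\eta)\,\partial f(e)+\eta\Big(1+\frac{d_o(p)}{M}\Big)\partial a(e)&&\text{for }e=(p,q)\text{ inside }B_o.\label{eq:flow}
\end{align}
\end{theorem}

\subsection{Rounding the linear program}

\subsubsection{The obstacle: heights do not match}

A natural attempt is to compute $\kappa=\Dec(f+a,M)$, sample a tour on each piece from Theorem~\ref{thm:lp}, and apply Lemma~\ref{lem:glue} with $v=f$. We have $c(\kappa)=\Oh(\OPT/M)$, so we can afford $t=\Oh(\eta M)$. However, a sample is close to $f$ only in expectation. For example, in a part of $G$ that is a grid, $f$ may be the average of a solution using all rows and one using all columns. Each of the two deviates from $f$ by $\Omega(M)$ on a piece of diameter $M$.

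The average of many independent samples is close to $f$ at most faces, but it is not integral, and rounding it directly destroys connectivity. Moreover, Lemma~\ref{lem:glue} needs closeness at \emph{all} faces.

\subsubsection{The remedy: mixing and repairing}

We replace the average by an integer-valued map that stays close to it, but almost everywhere copies a single sample up to an additive constant.

\begin{definition}[mixing map]
A map $\beta\colon\Z^m\to\Z$ is a \emph{mixing map} if it is nondecreasing in each coordinate and $\beta(x+\one)=\beta(x)+1$ for all $x$. It is \emph{$L$-pure at $x$} if there is an index $i$ such that $\beta(x+\nu)=\beta(x)+\nu_i$ for all $\nu\in\{-L,\dots,L\}^m$.
\end{definition}

Directly from the definition, every mixing map satisfies
\begin{equation}\label{eq:lipschitz}
\min_i\,(x'_i-x_i)\le\beta(x')-\beta(x)\le\max_i\,(x'_i-x_i).
\end{equation}

\begin{lemma}\label{lem:mix}
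For positive integers $m,L,N$, there is an explicit random mixing map $\beta\colon\Z^m\to\Z$, with at most $(mN)^m$ outcomes, such that for every $x\in\Z^m$ with average $\bar x$,
\begin{enumerate}
\item $|\beta(x)-\bar x|\le N$ and $\Ex[\beta(x)]=\bar x$, and
\item $\beta$ is $L$-pure at $x$ with probability at least $1-3m^2L/N$.
\end{enumerate}
\end{lemma}

Flat cycles can appear where the map switches from one sample to another. An arc $e$ is no longer flat once we add a directed cycle of $G$ through it. Let $\rho(e)$ be the minimum cost of such a cycle, and let $\rho(T)\coloneqq\sum_{e\in T}\rho(e)$. A single value $\rho(e)$ can be as large as $\OPT$, so it is not enough that switches are rare. What saves us is that mixing never creates flat cycles of the following kind.

\begin{definition}[diamond]
Let $y$ be a tour. A \emph{$y$-diamond from $p$ to $q$} is a cycle of $D$ that consists of two paths from $p$ to $q$, along each of which $y$ is nondecreasing.
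\end{definition}

Our main structural result says that all other flat cycles can be repaired at bounded total cost, \emph{even if every repair is paid for separately}. Consequently, if each repair is needed with small probability, the expected cost is small.

\begin{theorem}\label{thm:repair}
Let $y$ be a tour, $h$ a height function, and $L$ a positive integer. Suppose that $y$ varies by at most $L$ on each piece of $h$, and that no $y$-diamond is flat for $h$. Then there is a set $T\subseteq E$ that contains an arc of every flat cycle of $h$ and satisfies $\rho(T)=\Oh(L^6)\cdot(c(y)+c(h))$.
\end{theorem}

Finally, at the few faces where the mixed function is too far from $f$, we overwrite it by a shifted rounding of a function close to $f$. The next lemma makes Theorem~\ref{thm:repair} applicable there.

\begin{lemma}\label{lem:fallback}
Let $f$ be a fractional tour, $b=\Dec(f,1/2)$, and $\varphi\coloneqq f+\eta b$. In polynomial time, we can compute a tour $y_0$ of cost $\Oh(c(f)/\eta)$ such that $\varphi(q)\ge\varphi(p)+1$ for every $y_0$-diamond from $p$ to $q$.
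\end{lemma}

\section{Constructing decompositions}\label{sec:decomposition}

We use the Klein--Plotkin--Rao decomposition in the following form. Diameters are measured in the whole graph.

\begin{theorem}[{\cite{KPR93}; see also \cite[proof of Theorem~2.2]{OR15}}]\label{thm:kpr}
There are absolute constants $J$ and $C$ with the following property. Given a planar graph with nonnegative edge lengths and $\lambda>0$, we can compute in polynomial time $J$ partitions of its vertices into parts of diameter at most $C\lambda$, such that every closed ball of radius $\lambda$ is contained in a part of at least one of the partitions.\footnote{The construction cuts breadth-first search levels into bands for a constant number of rounds, and tries a constant number of offsets in each round. It is usually stated for unit lengths. For general lengths on $n'$ vertices, delete the edges longer than $\lambda$ and replace each other edge, of length $\ell$, by a path of $\lfloor n'\ell/\lambda\rfloor+1$ unit edges. Distances grow by a factor of at least $n'/\lambda$, and each ball of radius $\lambda$ ends up in a ball of radius $2n'$.}
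\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Apply Theorem~\ref{thm:kpr} to $D$ with lengths $\partial k$ and $\lambda\coloneqq s/C$. For $j\in\{1,\dots,J\}$, let $d_j(p)$ be the minimum of $\lambda$ and the distance from $p$ to the complement of its part in the $j$-th partition. Let $d_0\coloneqq0$. We have $|\partial d_j(e)|\le\partial k(e)$ for every arc $e$. If the ends of $e$ are in the same part, this is the triangle inequality, and otherwise both values of $d_j$ lie in $[0,\partial k(e)]$.

Hence $\psi_j\coloneqq3(k+d_j)/\lambda$ is monotone, and $c(\psi_j)\le6c(k)/\lambda$. Choose $\theta_j\in[0,1)$ with $c(\lfloor\psi_j+\theta_j\rfloor)\le c(\psi_j)$, and set
\[
\kappa\coloneqq\sum_{j=0}^J\lfloor\psi_j+\theta_j\rfloor.
\]
This is a height function of cost $\Oh(c(k)/s)$.

On a piece $P$ of $\kappa$, every summand is constant. So $k$ and all $k+d_j$ vary by less than $\lambda/3$ on $P$. Therefore each arc inside $P$ is shorter than $\lambda/3$, and each $d_j$ varies by less than $2\lambda/3$. Pick $p\in P$ and an index $j$ with $d_j(p)=\lambda$, which exists by Theorem~\ref{thm:kpr}. Then $d_j>\lambda/3$ on $P$, so no arc inside $P$ joins two parts of the $j$-th partition. As $P$ is connected, it lies in a single part.
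\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constant}]
Let $P$ be a piece of $b$, let $o\in P$, and take a shortest-path tree of $D$ rooted at $o$ for the lengths $\partial f$. An arc $e=(p,q)$ inside $P$ has length $f(q)-f(p)\le\dist_f(p,q)\le1/2$. If it were not in the tree, it would close a cycle of length at most $3/2$, which is impossible. So $D[P]$ is a subtree containing $o$. In particular, it has no cycle, and its paths starting at $o$ are shortest paths. Since $o$ was arbitrary, both claims follow.
\end{proof}

\section{A linear program of local tours}\label{sec:lp}

In this section we prove Theorem~\ref{thm:lp}. Fix a face $o$, and write $B\coloneqq B_o$.

\subsection{Optimizing over narrow tours}

Fix a spanning tree $A$ of $G$ (ignoring directions) all of whose arcs have $\partial a\ge1$. For $S\subseteq V$, let $\Phi(S)$ and $E(S)$ be the sets of faces and arcs incident to a vertex of $S$, and let $\delta(S)$ be the set of arcs of $G$ with exactly one endpoint in $S$.

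A \emph{labeling of $S$} is a map $g$ that assigns an integer in $[-3RM,3RM]$ to each face in $\Phi(S)\cap B$ and the symbol $*$ to each face in $\Phi(S)\setminus B$. We require that the arcs of $E(S)$ inside $B$ satisfy $\partial g\ge0$, and that the flat ones among them form a forest in $D$. An arc of $E(S)$ is \emph{marked} if it belongs to $A$ or its two faces have different labels.

\begin{definition}[narrow labeling]\label{def:narrow}
The empty labeling of $\emptyset$ is narrow. A labeling of $S\ne\emptyset$ is \emph{narrow} if
\begin{enumerate}
\item $S=V$, or $\delta(S)$ is a cycle of $D$ with at most $11RM$ marked arcs, and
\item $S$ is the disjoint union of a single vertex and two sets $S_1,S_2$, possibly empty, on which the restricted labelings are narrow.
\end{enumerate}
We denote by $\mathcal{N}_o$ the set of restrictions to $B$ of the narrow labelings of $V$.
\end{definition}

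Every $g\in\mathcal{N}_o$ is a tour on $B$ with $|g|\le3RM$.

\begin{lemma}\label{lem:dp}
Given $\mu\in\mathbb{Q}^B$, we can minimize $\sum_{p\in B}\mu_p\,g(p)$ over $g\in\mathcal{N}_o$ with $n^{\Oh(RM)}$ arithmetic operations.
\end{lemma}
\begin{proof}
The \emph{value} of a labeling of $S$ is the part of the sum that ranges over $\Phi(S)\cap B$. The \emph{state} of a narrow labeling consists of $S$, the labels on the cycle $\delta(S)$, and the information which faces of $B$ on this cycle are connected by flat arcs of $E(S)$. For $S\in\{\emptyset,V\}$, the state is just $S$.

There are $n^{\Oh(RM)}$ states. Indeed, $\delta(S)\cap A$ has at most $11RM$ elements and determines $S$ up to complementation. The label changes at most $11RM$ times along the cycle, and each run of equal integer labels is connected by flat arcs of $E(S)$.

We store one labeling per state and process the sets $S$ by increasing size. For each $S$, we try all partitions $S=\{v\}\cup S_1\cup S_2$ together with stored labelings of $S_1$ and $S_2$, and all labels for the at most three faces at $v$. If these data agree on common faces and form a labeling that satisfies Definition~\ref{def:narrow}~(i), we obtain a candidate. For each state we keep a candidate of minimum value.

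For correctness, let $g$ be a narrow labeling of $S$, with $S_1,S_2$ as in Definition~\ref{def:narrow}. Replace its restriction to $S_1$ by the stored labeling of the same state, whose value is no larger by induction. A face incident to both $S_1$ and $V\setminus S_1$ lies on the cycle $\delta(S_1)$. Hence the labels of all faces incident to $V\setminus S_1$ are unchanged. For the same reason, the flat arcs of $E(S)\setminus E(S_1)$ meet $\Phi(S_1)$ only on this cycle, where the old and the new forest make the same connections. So the result is a narrow labeling of $S$ with the same state and no larger value. After the same replacement for $S_2$, we have one of the candidates.
\end{proof}

\begin{lemma}\label{lem:radius}
A labeling of $V$ is narrow if every face is joined to $o$ by a path with at most $5RM$ marked arcs.
\end{lemma}
\begin{proof}
Take a shortest-path tree of $D$ rooted at $o$, where marked arcs have length $1$ and all others have length $0$. The arcs outside this tree form a spanning tree of $G$, which we root at a leaf. Every vertex then has at most two children. If $S\ne V$ consists of a vertex and its descendants, then $\delta(S)$ is a fundamental cycle of the shortest-path tree, and so it has at most $10RM+1$ marked arcs. The claim follows by induction over these sets.
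\end{proof}

\subsection{Approximating a tour by narrow tours}

An optimum tour may cross $B$ far more often than $a$ does. We keep it near $o$ and replace it by $a$ beyond a threshold $\tau$. The seam must be bought $\Oh(\tau)$ times, and we offset this by choosing $\tau$ with probability proportional to $1/\tau$.

\begin{lemma}\label{lem:truncate}
For every tour $f$, there are $\bar g_o\in\conv(\mathcal{N}_o)$ and a monotone function $r_o$ on $B$ that satisfy \eqref{eq:height} and \eqref{eq:flow} with $d_o=\dist_{f+a}(o,\cdot)$.
\end{lemma}
\begin{proof}
We may assume $f(o)=a(o)=0$. Let $k\coloneqq f+a$ and $d\coloneqq d_o$. Then $|f|\le d$ and $|k|\le d$ on $\Phi$, and $|a|\le M$ on $B$. For an integer $\tau$ with $M<\tau\le RM$, define
\[
U\coloneqq\{k+d>\tau\},\qquad W\coloneqq\{k-d<-\tau\},\qquad\Lambda\coloneqq\Phi\setminus(U\cup W),\qquad\sigma\coloneqq\one_U-\one_W.
\]
The functions $k+d$ and $k-d$ are monotone, and hence so are $\one_U$, $-\one_W$, and $\sigma$. An arc with exactly one end in $\Lambda$ has $\partial\sigma=1$. On $\Lambda$ we have $|f|\le d\le\tau$. Define two functions on $B$ by
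\[
g\coloneqq\begin{cases}f&\text{on }\Lambda,\\ a+2\tau\sigma&\text{elsewhere,}\end{cases}
\qquad\qquad
r\coloneqq\begin{cases}0&\text{on }\Lambda,\\ f+\tau\sigma&\text{elsewhere.}\end{cases}
\]

\begin{claim}
The function $r$ is monotone, and $g\in\mathcal{N}_o$.
\end{claim}
\begin{proof}[Proof of claim]
Both functions are monotone on $B\cap\Lambda$ and on $B\setminus\Lambda$. Let $e=(p,q)$ be an arc inside $B$. If it leaves $\Lambda$, then $\partial r(e)=f(q)+\tau\ge f(p)+\tau\ge0$. If it enters $\Lambda$, then $\partial r(e)=\tau-f(p)\ge\tau-f(q)\ge0$. In both cases, $\partial g(e)\ge2\tau-\tau-M\ge1$. Thus a flat cycle of $g$ would be flat for $f$ or for $a$. It follows that $g$ is a tour on $B$ with $|g|\le3\tau$.

Extend $g$ by $*$ to a labeling of $V$. We verify the condition of Lemma~\ref{lem:radius}. The arcs of $A$ and the arcs with exactly one end in $B$ have $\partial a\ge1$. So every marked arc has $\partial a\ge1$, or has $\partial\sigma\ge1$, or lies inside $\Lambda$ and has $\partial f\ge1$. Consider a face $p$.
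\begin{itemize}
\item Let $p\in B\setminus U$, and let $Q$ be a shortest $o$-$p$ path for the lengths $\partial k$. Both $d+k$ and $d-k$ are nondecreasing along $Q$. Hence $Q$ avoids $U$ and consists of a prefix in $\Lambda$ and a possibly empty suffix in $W$. So at most one of its arcs has $\partial\sigma\ge1$, and at most $\tau$ arcs of the prefix have $\partial f\ge1$. The forward arcs of $Q$ have total length $(d(p)+k(p))/2\le\tau/2$. Therefore $a$ rises by at most $\tau/2$ in total along $Q$. As $a(p)\ge-M$, it falls by at most $\tau/2+M$ in total. Altogether, $Q$ has at most $1+\tau+(\tau+M)\le3\tau$ marked arcs.
\item For $p\in B\setminus W$, the argument is symmetric. Here the backward arcs have total length $(d(p)-k(p))/2\le\tau/2$.
\item For $p\in B\cap U\cap W$, follow a shortest $p$-$o$ path for the lengths $\partial a$ up to its first face outside $U\cap W$. This path stays in $B$ and has at most $M+1\le\tau$ marked arcs. Continue as above.
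\item For $p\notin B$, follow the spanning tree $E\setminus A$ of $D$ towards $o$ up to the first face in $B$. Only the last arc is marked. Continue as above.
\end{itemize}
In each case we use at most $4\tau+1\le5RM$ marked arcs.
\end{proof}

The error $\chi\coloneqq g+r-f$ is zero on $B\cap\Lambda$ and equals $a+3\tau\sigma$ on $B\setminus\Lambda$. Hence, for $p\in B$ and for $e=(p,q)$ inside $B$,
\[
|\chi(p)|\le4\tau\cdot\one[p\notin\Lambda]\qquad\text{and}\qquad\partial\chi(e)\le4\tau\,\partial\sigma(e)+\partial a(e)\cdot\one[p\notin\Lambda].
\]
Now choose $\tau\in\{M+1,\dots,RM\}$ with probability $1/(\tau H)$, where $H\coloneqq\sum_{j=M+1}^{RM}1/j\ge\frac12\log_2R=8/\eta$. The event $p\notin\Lambda$ requires $\tau<2d(p)$, so
\[
\Ex|\chi(p)|\le\frac{8d(p)}{H}\le\eta\,d(p)\qquad\text{and}\qquad\Pr[p\notin\Lambda]\le\frac{2d(p)}{MH}\le\frac{\eta\,d(p)}{M}.
\]
The sum of $\partial\sigma(e)$ over all values of $\tau$ is at most $\partial(k+d)(e)+\partial(k-d)(e)=2\,\partial k(e)$. Thus $\Ex[4\tau\,\partial\sigma(e)]\le8\,\partial k(e)/H\le\eta\,\partial k(e)$. Therefore $\bar g_o\coloneqq\Ex[g]$ and $r_o\coloneqq\Ex[r]$ satisfy \eqref{eq:height} and \eqref{eq:flow}.
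\end{proof}

\subsection{Proof of Theorem~\ref{thm:lp}}

Take variables $f\in\mathbb{R}^\Phi$ and, for each face $o$, variables $d_o\in\mathbb{R}^\Phi$ and $\bar g_o,r_o\in\mathbb{R}^{B_o}$. We minimize $c(f)$ subject to $f$ being a fractional tour and, for every $o$,
\[
d_o(o)=0,\qquad|\partial d_o|\le\partial f+\partial a,\qquad\bar g_o\in\conv(\mathcal{N}_o),\qquad\partial r_o\ge0,\qquad\eqref{eq:height},\qquad\eqref{eq:flow}.
\]
Since $a$ is fixed, this is a linear program. Its value is nonnegative, and it is at most $\OPT$ by Lemma~\ref{lem:truncate}. Every feasible solution has $d_o\le\dist_{f+a}(o,\cdot)$, so \eqref{eq:height} and \eqref{eq:flow} remain valid when $d_o$ is replaced by this distance.

For rational polyhedra of polynomial facet complexity, optimization and separation reduce to each other in polynomial time. Moreover, either oracle lets us write a point of a polytope in $\mathbb{R}^j$ as a convex combination of at most $j+1$ vertices~\cite[Chapter~6]{GLS88}. The polytopes $\conv(\mathcal{N}_o)$ have bounded integral vertices, so Lemma~\ref{lem:dp} lets us separate over them. We can thus solve the linear program and decompose each $\bar g_o$ as required.\qed

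\section{Repairing flat cycles}\label{sec:repair}

\subsection{Proof of Theorem~\ref{thm:repair}}

We need the following bound on the weak coloring numbers of planar graphs.

\begin{theorem}[\cite{HOQRS17}]\label{thm:wcol}
For every planar graph and every positive integer $j$, the vertices can be linearly ordered so that the following holds. For each vertex $v$, the set $\WR(v)$ of those vertices $z$ that are the smallest vertex on some $v$-$z$ path with at most $j$ edges has size at most $\binom{j+2}{2}(2j+1)$.
\end{theorem}

The plan is to assign weights to the faces so that every arc with large $\rho(e)$ lies on a directed path between two heavy faces. Euler's formula then shows that these paths contain few independent cycles unless they form diamonds.

\paragraph{Preparation.}
Replace $y$ by $y+h$. The assumptions concern only the pieces of $h$, so they still hold. We now have $\partial h\le\partial y$, and it suffices to achieve $\rho(T)=\Oh(L^6)\,c(y)$.

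The flat arcs of $y$ form a forest in $D$, and both $y$ and $h$ are constant on its trees. Contract this forest. Every flat cycle of $h$ contains the arcs of a flat cycle of the contracted graph. Conversely, a flat $y$-diamond in the contracted graph extends through the trees to a flat $y$-diamond in $D$. So we may work in the contracted graph, which we again call $D$. Here $\partial y\ge1$ on all arcs. In particular, $D$ has no directed cycle.

For a value $\ell$ of $h$, obtain the plane digraph $D_\ell$ by contracting each connected component of $D[\{h>\ell\}]$ and of $D[\{h<\ell\}]$ and deleting loops. We call the resulting vertices \emph{outer}. Each of them is a source or a sink, and the other vertices induce $X_\ell\coloneqq D[\{h=\ell\}]$. Hence $D_\ell$ has no directed cycle, and its directed paths have at most $L+2$ arcs. An arc $e$ appears in at most $\partial h(e)+1\le2\,\partial y(e)$ of these digraphs. If $c_\ell$ denotes the total cost of the arcs of $D_\ell$, we therefore have
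\begin{equation}\label{eq:levels}
\sum_\ell c_\ell\le2c(y).
\end{equation}

\paragraph{Heavy vertices.}
Fix $\ell$. Apply Theorem~\ref{thm:wcol} to $D_\ell$ with $j=L+2$, and let $\omega=\Oh(L^3)$ be the resulting bound. Let $w_0(v)$ be the total cost of the arcs of $D_\ell$ at $v$, and set
\[
w(z)\coloneqq\sum_{v\colon z\in\WR(v)}w_0(v),\qquad\text{so that}\qquad\sum_zw(z)\le2\omega c_\ell.
\]
For $\lambda>0$, call $z$ \emph{heavy} if $w(z)>\lambda$, and let $n_\lambda$ be the number of heavy vertices. Let $H_\lambda$ be the union of all directed paths in $D_\ell$ between two distinct heavy vertices.

\begin{claim}\label{claim:heavy}
Every arc $e=(p,q)$ of $D_\ell$ with $\rho(e)>\omega\lambda$ belongs to $H_\lambda$.
\end{claim}
\begin{proof}
Let $U$ be the set of vertices that can be reached from $q$ by a directed path. No arc leaves $U$, and $e$ enters it. So the indicator function of the corresponding set of faces is a height function. Its circulation uses $e$ and costs at most $w_0(U)$, which gives $\rho(e)\le w_0(U)$.

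For $v\in U$, the smallest vertex on a directed $q$-$v$ path lies in $U\cap\WR(q)\cap\WR(v)$. Hence
\[
\omega\lambda<w_0(U)\le\sum_{z\in U\cap\WR(q)}w(z),
\]
and so $U$ contains a heavy vertex. Symmetrically, the set of vertices from which $p$ can be reached contains a heavy vertex; here we use the negative of its indicator function.
\end{proof}

The \emph{cycle rank} of a graph is the number of edges outside a maximal spanning forest. For a plane graph, it equals the number of bounded faces.

\begin{claim}\label{claim:rank}
The graph $H'_\lambda$ obtained from $H_\lambda$ by deleting the outer vertices has cycle rank at most $2n_\lambda$.
\end{claim}
\begin{proof}
We may assume that $H_\lambda$ is nonempty. Suppose it has $n_V$ vertices, $n_E$ arcs, and $n_F$ faces. A \emph{corner} is an angle between two consecutive arcs at a vertex. There are $2n_E$ corners, and each belongs to one face. Call a corner a \emph{switch} if its arcs both enter or both leave the vertex. (The corner at a vertex of degree one is a switch.)

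A vertex of $H_\lambda$ that is not heavy has an entering and a leaving arc, and so it has at least two corners that are not switches. By Euler's formula, the number of switches is at most
\[
2n_E-2(n_V-n_\lambda)\le2n_F+2n_\lambda.
\]
As there is no directed cycle, every boundary walk of a face has a positive even number of switches. Hence at most $n_\lambda$ faces have more than two switches.

A bounded face with exactly two switches has a single boundary walk, which consists of two directed paths with the same start and the same end. These paths differ, because the boundary of a bounded face contains a cycle. So they contain a $y$-diamond. All arcs of $H'_\lambda$ are flat for $h$, and therefore such a face is not a face of $H'_\lambda$.

Thus every bounded face of $H'_\lambda$ either contains a deleted vertex or is a face of $H_\lambda$ with more than two switches. The deleted vertices are sources or sinks of $H_\lambda$, and hence heavy. So there are at most $n_\lambda$ faces of each kind.
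\end{proof}

\paragraph{Choosing $T$.}
Let $T_\ell$ consist of the arcs of $X_\ell$ outside a maximal spanning forest of maximum $\rho$-weight. By the greedy algorithm, the number of arcs $e\in T_\ell$ with $\rho(e)>\omega\lambda$ is the cycle rank of the subgraph of $X_\ell$ formed by all arcs with $\rho(e)>\omega\lambda$. This subgraph is contained in $H'_\lambda$ by Claim~\ref{claim:heavy}. Claim~\ref{claim:rank} now yields
\[
\rho(T_\ell)\le\omega\int_0^\infty2n_\lambda\,d\lambda=2\omega\sum_zw(z)\le4\omega^2c_\ell.
\]
The set $T\coloneqq\bigcup_\ell T_\ell$ meets every flat cycle of $h$, and $\rho(T)\le8\omega^2c(y)$ by \eqref{eq:levels}.\qed

\subsection{Proof of Lemma~\ref{lem:fallback}}

If a diamond has no backward arcs, its $\partial f$-length is $2(f(q)-f(p))$, and so $f(q)\ge f(p)+1$. We choose $y_0$ so that the backward arcs of any $y_0$-diamond are short in total.

By Corollary~\ref{cor:constant}, every piece of $b$ induces a tree, which we root arbitrarily. For a face $p$, consider the tree path from the root to $p$. Let $f^+(p)$ be the total $\partial f$-length of its arcs that point away from the root, and let $f^-(p)$ be minus the total length of its other arcs. On each piece, $f^+$ and $f^-$ are monotone and $\partial f^++\partial f^-=\partial f$. Moreover, $0\le f^+\le1/2$ and $-1/2\le f^-\le0$. For $\theta\in[0,1)$, let
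\[
y_0\coloneqq\lfloor8f^+/\eta+\theta\rfloor+\lfloor8f^-/\eta+\theta\rfloor+(8/\eta+1)\,b.
\]
By Lemma~\ref{lem:glue} with $v=0$ and $t=4/\eta$, this is a height function whose flat arcs are flat for $b$. So it is a tour. For random $\theta$, its expected cost is at most $8c(f)/\eta+(16/\eta+1)\,c(b)=\Oh(c(f)/\eta)$. We choose the best $\theta$.

Consider a $y_0$-diamond from $p$ to $q$. The backward arcs of its two paths are flat for $y_0$. They therefore lie inside pieces of $b$ and are flat for both rounded terms. In particular, $b$ is nondecreasing along both paths, and $j\coloneqq b(q)-b(p)\ge1$ because $b$ is a tour. Each path splits into at most $j+1\le2j$ maximal subpaths inside pieces. Each such subpath first moves towards the root and then away from it.

While it moves away from the root, forward arcs leave $f^-$ unchanged, and backward arcs decrease $f^-$ by their length without changing $\lfloor8f^-/\eta+\theta\rfloor$. So these backward arcs have total length less than $\eta/8$. The same argument, with $f^+$, applies while the subpath moves towards the root. Hence all backward arcs of the diamond together have length at most $2\cdot2j\cdot2\cdot\eta/8=\eta j$.

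The $\partial f$-length of the diamond equals $2(f(q)-f(p))$ plus twice the length of its backward arcs, and it is at least $2$. We conclude that $\varphi(q)-\varphi(p)=f(q)-f(p)+\eta j\ge1$.\qed

\section{A PTAS for planar ATSP}\label{sec:ptas}

\subsection{Proof of Lemma~\ref{lem:mix}}

For $x\in\Z^m$ and $t\in\Z$, let
\[
S(x,t)\coloneqq\sum_{i=1}^m\Big\lfloor\frac{x_i-t}{N}\Big\rfloor\qquad\text{and}\qquad\beta_0(x)\coloneqq\max\{t\in\Z\colon S(x,t)\ge0\}.
\]
Then $\beta_0$ is a mixing map. From $m(\bar x-t-N+1)/N\le S(x,t)\le m(\bar x-t)/N$, we get $\xi(x)\coloneqq\beta_0(x)-\bar x\in(-N,0]$. Adding $mN$ to one coordinate of $x$ changes $S$ in the same way as subtracting $N$ from $t$. So it increases both $\beta_0(x)$ and $\bar x$ by $N$, and $\xi$ has period $mN$ in each coordinate.

Choose $\vartheta\in\{0,\dots,mN-1\}^m$ uniformly at random, and define the mixing map
\[
\beta(x)\coloneqq\beta_0(x+\vartheta)-\beta_0(\vartheta)=\bar x+\xi(x+\vartheta)-\xi(\vartheta).
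\]
Since $\xi(x+\vartheta)$ and $\xi(\vartheta)$ have the same distribution, property~(i) follows.

For~(ii), let $x'\coloneqq x+\vartheta$. With probability at least $1-\binom m2(4L+1)/N\ge1-3m^2L/N$, every difference $x'_j-x'_i$ with $j\ne i$ has distance more than $2L$ from $N\Z$. Assume this, and let $t\coloneqq\beta_0(x')$. Because $S(x',t)\ge0>S(x',t+1)$, there is an $i$ with $x'_i-t\in N\Z$. Let $\nu\in\{-L,\dots,L\}^m$, and replace $x'$ by $x'+\nu$ and $t$ by $t+\nu_i$. The $i$-th numerator in $S(x',t)$ is unchanged. Every other numerator changes by at most $2L$, so it stays strictly between the same two multiples of $N$. Hence neither $S(x',t)$ nor $S(x',t+1)$ changes, and $\beta_0(x'+\nu)=\beta_0(x')+\nu_i$.\qed

\subsection{The algorithm}

We first describe a randomized algorithm. Recall that $R=2^{16/\eta}$, and define the integers
\[
m\coloneqq\frac{R^2}{\eta^{16}},\qquad L\coloneqq\frac{mR}{\eta},\qquad\Pi\coloneqq(2L+1)^{(2L+1)^{m+1}},\qquad N\coloneqq\frac{m^2L^8\,\Pi}{\eta},\qquad M\coloneqq\frac N\eta.
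\]
It is essential that $R$ does not depend on $M$, so that $M$ can be chosen last.

\begin{enumerate}[label=\arabic*.,itemsep=0.4em]
\item Compute $f$, the distributions, and the functions $r_o$ from Theorem~\ref{thm:lp}. Compute $b$, $\varphi=f+\eta b$, and $y_0$ from Lemma~\ref{lem:fallback}. Let
\[
\kappa\coloneqq\Dec(f+a+b,\,M)\qquad\text{and}\qquad z_0\coloneqq\Dec(y_0,\,\eta^{-2}).
\]
In each piece $P$ of $\kappa$, fix a face $o=o_P$. Note that $P\subseteq B_o$.

\item Draw independent random functions $u_0,u_1,\dots,u_m\colon\Phi\to\Z$ as follows, where each $\theta_i$ is uniform in $[0,1)$. Let $u_0\coloneqq\lfloor\varphi+\theta_0\rfloor$. For $i\ge1$ and each piece $P$ of $\kappa$, draw $g$ from the distribution belonging to $o=o_P$, and set
\[
u_i\coloneqq g+\lfloor r_o+\varphi(o)+\theta_i\rfloor\quad\text{on }P.
\]
For fixed $i$, the draws in different pieces may depend on each other arbitrarily.

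\item Let $v_i\coloneqq u_i+(20RM+1)\,\kappa$ for $i\ge1$. Let $y\coloneqq y_0+u_0+\sum_{i=1}^mv_i$ and $z\coloneqq\Dec(y,L)$.

\item Draw $\beta$ from Lemma~\ref{lem:mix} and a uniformly random $K\in\{5N+1,\dots,6N\}$, independently of each other and of Step~2. Define the mixing map
\[
\alpha(x_0,\dots,x_m)\coloneqq\operatorname{median}\{x_0-K,\ \beta(x_1,\dots,x_m),\ x_0+K\}.
\]
Applying these maps at every face, let $u_\beta\coloneqq\beta(u_1,\dots,u_m)$ and $u_\alpha\coloneqq\alpha(u_0,\dots,u_m)$. Set
\[
h\coloneqq u_\alpha+(12N+1)\,\kappa+z+z_0.
\]

\item By a minimum spanning tree computation, find a set $F\subseteq E$ of minimum $\rho(F)$ that connects $V$ together with the support of $\partial h$. Add to $\partial h$ a cheapest directed cycle through each arc of $F$, and return the result.
\end{enumerate}

We show below that $y$ is a tour and that $h$ is a height function. So all steps are well defined, and the output is a tour. The deterministic objects from Step~1 satisfy
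\begin{equation}\label{eq:basic}
\begin{gathered}
c(\varphi)\le c(f)+\Oh(\eta)\,\OPT,\qquad c(y_0)=\Oh(1/\eta)\,\OPT,\\
c(z_0)=\Oh(\eta)\,\OPT,\qquad c(\kappa)=\Oh(1/M)\,\OPT.
\end{gathered}
\end{equation}

\subsection{Bounding the cost of the height function}

\begin{lemma}\label{lem:samples}
For each $i\ge1$, the following holds.
\begin{enumerate}
\item Every arc $e$ inside a piece of $\kappa$ satisfies $\Ex[\partial u_i(e)]\le(1+\eta)\,\partial f(e)+2\eta\,\partial a(e)$.
\item At every face, $|\Ex[u_i]-\varphi|\le2N$ and $|u_i-\Ex[u_i]|\le7RM$.
\item The function $u_i$ is a tour on each piece of $\kappa$, and $v_i$ is a tour.
\end{enumerate}
Moreover, $y$ is a tour, $\Ex[c(y)]=\Oh(mR)\,\OPT$, and $\Ex[c(z)]=\Oh(\eta)\,\OPT$.
\end{lemma}
\begin{proof}
On a piece $P$ with $o=o_P$, we have $d_o\le M$, $|b-b(o)|\le M$, and $\Ex[u_i]=\bar g_o+r_o+\varphi(o)$. So \eqref{eq:flow} gives~(i), and \eqref{eq:height} gives $|\Ex[u_i]-\varphi|\le\eta\,d_o+\eta\,|b-b(o)|\le2N$. Since $|g|\le3RM$, we also have $|u_i-\Ex[u_i]|\le6RM+1$, which proves~(ii).

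On $P$, the function $u_i$ is the sum of a tour and a monotone integral function, and hence a tour. By~(ii), $|u_i-u_0|\le7RM+2N+1\le10RM$. Lemma~\ref{lem:glue} with $v=u_0$ and $t=10RM$ shows that $v_i$ is a tour. Together with~(i) and \eqref{eq:basic}, it also gives
\[
\Ex[c(v_i)]\le(1+\eta)\,c(f)+2\eta\,c(a)+c(\varphi)+(40RM+1)\,c(\kappa)=\Oh(R)\,\OPT.
\]
The claims about $y$ follow by summing, as $R\ge1/\eta$. The claim about $z$ follows from Theorem~\ref{thm:dec} and the choice of $L$.
\end{proof}

We call a face $p$ \emph{clamped} if $|u_\beta(p)-u_0(p)|>K$. At all other faces, $u_\alpha=u_\beta$.

\begin{lemma}\label{lem:clamp}
Conditioned on any outcome of $u_0$, each face is clamped with probability at most $49\eta^{14}$.
\end{lemma}
\begin{proof}
Let $\bar u$ be the average of $u_1(p),\dots,u_m(p)$. By Lemma~\ref{lem:mix}~(i) and Lemma~\ref{lem:samples}~(ii),
\[
|u_\beta(p)-u_0(p)|\le N+|\bar u-\Ex[\bar u]|+2N+1.
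\]
So $p$ is clamped only if $|\bar u-\Ex[\bar u]|\ge N$. This event is independent of $u_0$. By Chebyshev's inequality, its probability is at most $(7RM)^2/(mN^2)=49\eta^{14}$.
\end{proof}

\begin{lemma}\label{lem:costh}
The function $h$ is a height function, and $\Ex[c(h)]\le c(f)+\Oh(\eta)\,\OPT$. Every flat arc of $h$ is flat for each of $u_\alpha$, $\kappa$, $z$, and $z_0$.
\end{lemma}
\begin{proof}
On each piece of $\kappa$, all of $u_0,\dots,u_m$ are monotone, and hence so are $u_\beta$ and $u_\alpha$. Moreover, $|u_\alpha-u_0|\le6N$. We apply Lemma~\ref{lem:glue} with $v=u_0$ and $t=6N$ to $h'\coloneqq u_\alpha+(12N+1)\kappa$. This proves everything except the cost bound.

If $e$ is not inside a piece of $\kappa$, the same lemma gives $\Ex[\partial h'(e)]\le\partial\varphi(e)+(24N+1)\,\partial\kappa(e)$. If $e$ is inside a piece, then $\partial h'(e)=\partial u_\alpha(e)$. This equals $\partial u_\beta(e)$ unless an end of $e$ is clamped. In any case it is at most $\partial u_\beta(e)+\partial u_0(e)$, by \eqref{eq:lipschitz} applied to the median. By Lemma~\ref{lem:mix}~(i), $\Ex[\partial u_\beta(e)]$ is the average of $\Ex[\partial u_1(e)],\dots,\Ex[\partial u_m(e)]$. Lemmas~\ref{lem:samples}~(i) and~\ref{lem:clamp} therefore yield
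\[
\Ex[\partial h'(e)]\le(1+\eta)\,\partial f(e)+2\eta\,\partial a(e)+98\eta^{14}\,\partial\varphi(e).
\]
Now sum over all arcs, and use \eqref{eq:basic}, $N=\eta M$, and $\Ex[c(z)]=\Oh(\eta)\,\OPT$.
\end{proof}

\subsection{Bounding the cost of the repairs}

We define two sets of potential repairs, which are needed only in the analysis. Each set is fixed before the random choices that decide which of its arcs are used.

\begin{lemma}\label{lem:T0}
There is a set $T_0\subseteq E$, depending only on $u_0$, that meets every flat cycle of $u_0+z_0$ and satisfies $\Ex[\rho(T_0)]=\Oh(\eta^{-13})\,\OPT$.
\end{lemma}
\begin{proof}
Each piece of $u_0+z_0$ lies in a piece of $z_0$, where $y_0$ varies by at most $\eta^{-2}$. By Lemma~\ref{lem:fallback}, every $y_0$-diamond from $p$ to $q$ has $u_0(q)\ge u_0(p)+1$, so it is not flat for $u_0+z_0$. Apply Theorem~\ref{thm:repair} and \eqref{eq:basic}.
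\end{proof}

We call the pieces of $\kappa+z$ \emph{cells}. Each cell lies in a piece of $\kappa$, and any two of its faces have $\dist_y$-distance at most $L$. Since $\partial u_0\le\partial y$ and $\partial v_i\le\partial y$, each of $y,u_0,\dots,u_m$ varies by at most $L$ on a cell. Fix a face $p_Z$ in each cell $Z$, depending only on $u_0,\dots,u_m$, and let
\[
\nu(p)\coloneqq\big(u_i(p)-u_i(p_Z)\big)_{i=0}^m\in\{-L,\dots,L\}^{m+1}\qquad\text{for }p\in Z.
\]

\begin{lemma}\label{lem:T}
There is a set $T\subseteq E$, depending only on $u_0,\dots,u_m$, that meets every flat cycle of $h$ for every choice of $\beta$ and $K$, and that satisfies $\Ex[\rho(T)]=\Oh(L^7\,\Pi)\,\OPT$.
\end{lemma}
\begin{proof}
A \emph{pattern} is the restriction to $\{-L,\dots,L\}^{m+1}$ of a mixing map that sends $0$ to $0$. By \eqref{eq:lipschitz}, its values lie in $\{-L,\dots,L\}$, so there are at most $\Pi$ patterns. For a pattern $\pi$, define
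\[
h_\pi\coloneqq\pi\circ\nu+(2L+1)(\kappa+z).
\]
Inside a cell, \eqref{eq:lipschitz} gives $0\le\partial(\pi\circ\nu)\le\partial y$. By Lemma~\ref{lem:glue} with $v=0$ and $t=L$, the function $h_\pi$ is a height function whose pieces lie in cells, and $c(h_\pi)\le c(y)+(4L+1)\,c(\kappa+z)$. Hence $\Ex[c(y)+c(h_\pi)]=\Oh(L)\,\OPT$.

Consider a $y$-diamond from $p$ to $q$ inside a cell. Its backward arcs are flat for $y$, and hence for every summand of $y$. So it is a $y_0$-diamond, and $u_0(q)\ge u_0(p)+1$ by Lemma~\ref{lem:fallback}. For $i\ge1$, it is also a $v_i$-diamond. The tour $v_i$ is not constant on it, whereas $\kappa$ is, so $u_i(q)\ge u_i(p)+1$. By \eqref{eq:lipschitz}, we get $h_\pi(q)\ge h_\pi(p)+1$. Thus no $y$-diamond is flat for $h_\pi$.

Theorem~\ref{thm:repair} now gives a set $T_\pi$ that meets every flat cycle of $h_\pi$ and satisfies $\Ex[\rho(T_\pi)]=\Oh(L^7)\,\OPT$. Let $T$ be the union of these sets. By Lemma~\ref{lem:costh}, a flat cycle of $h$ lies in a cell $Z$ and is flat for $u_\alpha$. Let $x\coloneqq(u_i(p_Z))_{i=0}^m$, and consider the pattern $\pi\coloneqq\alpha(x+\cdot)-\alpha(x)$. On $Z$, the functions $u_\alpha$ and $h_\pi$ differ by a constant. So the cycle meets $T_\pi$.
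\end{proof}

\begin{lemma}\label{lem:costF}
We have $\Ex[\rho(F)]=\Oh(\eta)\,\OPT$.
\end{lemma}
\begin{proof}
Call a cell $Z$ \emph{good} if $\beta$ is $L$-pure at $(u_i(p_Z))_{i=1}^m$ and $|u_\beta(p_Z)-u_0(p_Z)|$ differs from $K$ by more than $2L$. Otherwise, call it \emph{bad}. Conditioned on $u_0,\dots,u_m$, Lemma~\ref{lem:mix}~(ii) shows that a cell is bad with probability at most
\begin{equation}\label{eq:bad}
\frac{3m^2L}{N}+\frac{4L+1}{N}\le\frac{8m^2L}{N}=\frac{8\eta}{L^7\,\Pi}.
\end{equation}
On a cell $Z$, the function $u_\beta-u_0$ stays within $2L$ of its value at $p_Z$. So a good cell is of one of two types:
\begin{enumerate}[label=(\alph*)]
\item no face of $Z$ is clamped, and $u_\alpha-u_i$ is constant on $Z$ for some $i\ge1$; or
\item every face of $Z$ is clamped, and $u_\alpha-u_0$ is constant on $Z$.
\end{enumerate}
Define
\[
F'\coloneqq\{(p,q)\in T_0\colon p\text{ is clamped}\}\ \cup\ \{(p,q)\in T\colon p\text{ lies in a bad cell}\}.
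\]
By Lemma~\ref{lem:costh}, a flat cycle of $h$ lies in a cell $Z$ and is flat for $u_\alpha$ and $z_0$. The cell is not of type~(a), because $u_i$ is a tour on $Z$. If it is of type~(b), then the cycle is flat for $u_0+z_0$ and contains an arc of $T_0$, which lies in $F'$. If the cell is bad, then the cycle contains an arc of $T$, which again lies in $F'$.

Hence every minimal cut of $G$ meets $F'$ or the support of $\partial h$, and so $\rho(F)\le\rho(F')$. We bound the first part of $F'$ by conditioning on $u_0$ and using Lemmas~\ref{lem:clamp} and~\ref{lem:T0}. We bound the second part by conditioning on $u_0,\dots,u_m$ and using \eqref{eq:bad} and Lemma~\ref{lem:T}. This gives
\[
\Ex[\rho(F')]\le49\eta^{14}\,\Ex[\rho(T_0)]+\frac{8\eta}{L^7\,\Pi}\,\Ex[\rho(T)]=\Oh(\eta)\,\OPT.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The algorithm returns a tour of cost $c(h)+\rho(F)$. By Lemmas~\ref{lem:costh} and~\ref{lem:costF}, and because $c(f)\le\OPT$, its expected cost is at most $(1+\Oh(\eta))\,\OPT$. For a suitable integer $1/\eta=\Oh(\lceil1/\varepsilon\rceil)$, this is at most $(1+\varepsilon)\,\OPT$. All parameters depend only on $\varepsilon$, so every step takes polynomial time.

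To remove the randomness, recall that the draws in different pieces need not be independent. For each $i\ge1$, we make them all with a single uniform number in $[0,1)$, dividing $[0,1)$ into intervals according to the distribution of each piece. Then each $u_i$ has $n^{\Oh(1)}$ outcomes, and the pair $(\beta,K)$ has a constant number of outcomes. We run the algorithm on all combinations and return the cheapest tour found.

The tour is given as a vector of multiplicities. To obtain a closed walk of polynomial length, decompose it into at most $n$ distinct directed cycles with integer multiplicities, keep one copy of each, and take an Euler tour.\qed

\begin{thebibliography}{AGKKW98}\small

\bibitem[AGKKW98]{AGKKW98} S.~Arora, M.~Grigni, D.~Karger, P.~Klein, and A.~Woloszyn. A polynomial-time approximation scheme for weighted planar graph TSP. In \emph{Proc.\ SODA}, 1998.

\bibitem[AGMOS17]{AGMOS17} A.~Asadpour, M.~X. Goemans, A.~M\k{a}dry, S.~Oveis Gharan, and A.~Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{Operations Research} 65, 2017.

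\bibitem[Bak94]{Bak94} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{Journal of the ACM} 41, 1994.

\bibitem[CGK06]{CGK06} M.~Charikar, M.~X. Goemans, and H.~Karloff. On the integrality ratio for the asymmetric traveling salesman problem. \emph{Mathematics of Operations Research} 31, 2006.

\bibitem[Dac08]{Dac08} B.~Dacorogna. \emph{Direct Methods in the Calculus of Variations}. Second edition, Springer, 2008.

\bibitem[ES14]{ES14} J.~Erickson and A.~Sidiropoulos. A near-optimal approximation algorithm for asymmetric TSP on embedded graphs. In \emph{Proc.\ SoCG}, 2014.

\bibitem[GJT76]{GJT76} M.~R. Garey, D.~S. Johnson, and R.~E. Tarjan. The planar Hamiltonian circuit problem is NP-complete. \emph{SIAM Journal on Computing} 5, 1976.

\bibitem[GKP95]{GKP95} M.~Grigni, E.~Koutsoupias, and C.~Papadimitriou. An approximation scheme for planar graph TSP. In \emph{Proc.\ FOCS}, 1995.

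\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[Has81]{Has81} R.~Hassin. Maximum flow in $(s,t)$ planar networks. \emph{Information Processing Letters} 13, 1981.

\bibitem[HOQRS17]{HOQRS17} J.~van den Heuvel, P.~Ossona de Mendez, D.~Quiroz, R.~Rabinovich, and S.~Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. \emph{European Journal of Combinatorics} 66, 2017. arXiv:1602.09052.

\bibitem[HY26]{HY26} M.~Hajiaghayi and C.~Yun. A common improved bound for asymmetric TSP and path TSP. arXiv:2611.18498, 2026.

\bibitem[Kar00]{Kar00} D.~R. Karger. Minimum cuts in near-linear time. \emph{Journal of the ACM} 47, 2000.

\bibitem[Kle08]{Kle08} P.~N. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. \emph{SIAM Journal on Computing} 37, 2008.

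\bibitem[KLS15]{KLS15} M.~Karpinski, M.~Lampis, and R.~Schmied. New inapproximability bounds for TSP. \emph{Journal of Computer and System Sciences} 81, 2015.

\bibitem[KNK93]{KNK93} S.~Khuller, J.~Naor, and P.~Klein. The lattice structure of flow in planar graphs. \emph{SIAM Journal on Discrete Mathematics} 6, 1993.

\bibitem[KPR93]{KPR93} P.~Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{Proc.\ STOC}, 1993.

\bibitem[Le26]{Le26} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem[MSS16]{MSS16} D.~Marx, A.~Salmasi, and A.~Sidiropoulos. Constant-factor approximations for asymmetric TSP on nearly-embeddable graphs. In \emph{Proc.\ APPROX/RANDOM}, 2016.

\bibitem[NTZ25]{NTZ25} M.~Neuwohner, V.~Traub, and R.~Zenklusen. Approximation schemes for planar graph connectivity problems. arXiv:2512.21128, 2025.

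\bibitem[OR15]{OR15} M.~I. Ostrovskii and D.~Rosenthal. Metric dimensions of minor excluded graphs and minor exclusion in groups. \emph{International Journal of Algebra and Computation} 25, 2015. arXiv:1409.3287.

\bibitem[OS11]{OS11} S.~Oveis Gharan and A.~Saberi. The asymmetric traveling salesman problem on graphs with bounded genus. In \emph{Proc.\ SODA}, 2011. arXiv:0909.2849.

\bibitem[STV20]{STV20} O.~Svensson, J.~Tarnawski, and L.~A. V\'egh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. \emph{Journal of the ACM} 67, 2020.

\bibitem[TV22]{TV22} V.~Traub and J.~Vygen. An improved approximation algorithm for the asymmetric traveling salesman problem. \emph{SIAM Journal on Computing} 51, 2022.

\bibitem[Vyg26]{Vyg26} J.~Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334, 2026.

\end{thebibliography}

\end{document}
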